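# Conway mutation preserves quasipositivity, the braid index, the arc index and τ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orevkov proved that the summands of a quasipositive connected sum are quasipositive by cutting a complex curve along a Levi-flat ball. We cut along a Conway sphere instead and reglue the pieces symplectically. This shows that quasipositivity is a mutation invariant. The three-dimensional part of the argument shows that mutation preserves the braid index and the arc index of every link. A related four-term relation shows that it preserves the Ozsváth–Szabó invariant τ.

## 1. Introduction

All links are oriented links in $S^3$. Let $S$ be a smooth sphere meeting a link $L$ transversally in four points. A *mutant* of $L$ is obtained by removing one of the balls bounded by $S$ and regluing it by a half-turn that permutes the four points freely. If the orientations then fail to match, all strands in that ball are reversed.

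### Previous results

Mutation preserves the HOMFLY and Kauffman polynomials. Whether it preserves the braid index or the arc index has been an open problem; see the introduction of Jin and Lee [JL]. For the braid index, invariance follows when the Morton–Franks–Williams bound is sharp for both links. For the arc index, it was known for alternating links and for some families of Montesinos knots [JL].

In dimension four, mutation is usually destructive. A slice knot can have a non-slice mutant [Pi], and the slice genera of two mutants can be any two nonnegative integers [KL]. Being the closure of a positive braid is not preserved either [St].

Kotelskiy, Watson and Zibrowius proved that mutation preserves Rasmussen's invariant over every field [KWZ1]; see also [KWZ2]. Knot Floer homology is preserved with its δ-grading [Z], but not with its bigrading [OS2]. Lambert-Cole [La] obtained equality of τ for certain twist families of mutants.

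### New results

A link is *quasipositive* if it is the closure of a product of conjugates of the Artin generators. Write $g_4$ for the smooth slice genus. Write $\overline{tb}$ and $\overline{sl}$ for the maximal Thurston–Bennequin and self-linking numbers of a link.

**Theorem 1.** *Every mutant of a quasipositive link is quasipositive. Every mutant of a quasipositive knot $K$ has slice genus $g_4(K)$. In particular, all mutants of a quasipositive slice knot are ribbon.*

**Theorem 2.** *Mutant links have the same $\overline{tb}$ and the same $\overline{sl}$. They have the same braid index and the same arc index.*

**Theorem 3.** *Let $y$ be a real-valued homomorphism on the smooth concordance group. Suppose that $|y|\le g_4$ and that $y$ is unchanged by reversing the orientation of a knot. Then $|y(K)-y(K')|\le\frac12$ for mutant knots $K,K'$. Consequently mutation preserves τ, and it preserves $\Upsilon(2/n)$ for every integer $n\ge2$.*

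To my knowledge all three theorems are new. Applied to half of Rasmussen's invariant, Theorem 3 also recovers the result of [KWZ1] quoted above.

### Method

The key idea comes from Orevkov [Or]. He spans the sphere of a connected sum by a 3-ball foliated by holomorphic discs. Positivity of intersections then forces a complex curve to meet that ball in an unknotted arc.

For a Conway sphere we get two arcs, each transverse to the discs. They can be moved to a position with all the symmetries of mutation (Lemma 5). The complex structure does not survive regluing, but a Thurston-type construction gives a symplectic form for which the reglued surface is symplectic.

The preparatory Lemma 4 puts the sphere in a symmetric contact position. It uses Giroux's convex surfaces, as Etnyre and Honda [EH] did for connected sums, and it leads directly to Theorem 2. Theorem 3 is a four-dimensional version of the identity (4) in that proof. Holomorphic discs are needed only for Theorem 1.

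## 2. Preliminaries

### 2.1. Dividing functions

Let β be a 1-form on a closed oriented surface $S$. Call $u:S\to\mathbb R$ *dividing* if
$$u\,d\beta+\beta\wedge du>0 .$$
Dividing functions form a convex cone. On $\mathbb R_x\times S$ we have
$$(\beta+u\,dx)\wedge d(\beta+u\,dx)=dx\wedge(u\,d\beta+\beta\wedge du).\tag{1}$$
This also holds if $u$ depends on $x$. So $\beta+u\,dx$ is a positive contact form exactly when each $u(x,\cdot)$ is dividing.

### 2.2. The model

Use coordinates $z=s+it$ and $w=re^{i\psi}$ on $\mathbb C^2$. Let $D$ be the closed unit ball, and put
$$\lambda_0=\tfrac12(s\,dt-t\,ds+r^2d\psi),\qquad \xi_0=\ker\lambda_0|_{S^3}.$$
Let
$$\Delta=D\cap\{s=0\},\qquad S_0=\partial\Delta,\qquad H_\pm=S^3\cap\{\pm s\ge0\}.$$
The *poles* of $S_0$ are the points $t=\pm1$. Its characteristic foliation consists of the *meridians* ψ = const.

Let $G$ be the Klein four-group whose nontrivial elements are
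$$(z,w)\mapsto(z,-w),\quad(\bar z,\bar w),\quad(\bar z,-\bar w).$$
It preserves $H_\pm$, $\Delta$, $\xi_0$ and the orientation of $D$. Its nontrivial elements act on $S_0$ as the half-turns about three perpendicular axes. For $\rho\in G$ there is a sign $\varepsilon=\varepsilon(\rho)$ with $\rho^*\lambda_0=\varepsilon\lambda_0$ and $\rho^*t=\varepsilon t$.

The holomorphic flow $\dot z=1-z^2$, $\dot w=-zw$ preserves $S^3$ and commutes with $G$. Along $S_0$, the form $\lambda_0$ takes the value $-t$ on its generator. Flowing $S_0$ for time $x$ therefore gives a $G$-equivariant embedding $\mathbb R\times S_0\subset S^3$ on which $\xi_0$ is defined by
$$\alpha_0=\beta_0-t\,dx,\qquad \beta_0=\tfrac12(1-t^2)\,d\psi .$$
The orientation is $dx\wedge dt\wedge d\psi$, and $\rho^*\alpha_0=\varepsilon\alpha_0$.

Away from the poles, $u$ is dividing for $\beta_0$ exactly when $\partial_t\big(u/(1-t^2)\big)<0$. Hence:

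(∗) For every smooth $c:S^1\to(-1,1)$, there is a dividing function for $\beta_0$ that equals $-t$ near the poles, is positive for $t<c(\psi)$, and is negative for $t>c(\psi)$.

### 2.3. Mutation in the model

A link $L$ is in *standard position* if near $S_0$ it coincides with $\mathbb R\times P$, where $P\subset S_0$ is a free $G$-orbit. Call a point of $P$ *positive* if $L$ enters $H_+$ there, and *negative* otherwise. There are two points of each sign, so each $\rho\in G$ preserves all signs or reverses all signs.

Fix ρ. Put $X_0=L\cap H_+$ and $Y_0=L\cap H_-$. Let $X_1=\rho X_0$ and $Y_1=\rho Y_0$, with orientations reversed if ρ reverses the signs. Define
$$L_{ij}=Y_i\cup X_j .$$
Then $L_{00}=L$, and $L_{01}$ is a mutant of $L$. Up to reversing all components,
$$L_{11}=\rho L_{00},\qquad L_{10}=\rho L_{01}.\tag{2}$$

The three nontrivial choices of ρ give the three mutations of $L$ in $H_+$. This set of mutations does not depend on how the sphere is identified with $S_0$. Indeed, $G$ is the kernel of the action of the mapping class group of $(S_0,P)$ on isotopy classes of essential simple closed curves [FM, §2.2.5].

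### 2.4. Quoted results

**(A) Convex surfaces** ([Gi]; [Ge, §§4.6, 4.8]). A closed oriented surface $S$ in a contact manifold $(M,\ker\alpha)$ can be perturbed so that its characteristic foliation is Morse–Smale. The perturbation can be fixed near given nondegenerate sources and sinks. Then $\alpha|_S$ has a dividing function. If $S$ is a sphere and $M$ is tight, there are no closed leaves, and the zero set of any dividing function is one circle.

**(B) Tight structures** [E1, E2]. A weakly symplectically fillable contact structure is tight. A positive tight contact structure on $S^3$ is isomorphic to $\xi_0$. Two tight contact structures on a 3-ball that agree near the boundary are isotopic relative to the boundary.

**(C) Filling by discs** ([BG, Gr, E1, BK, GS]; see also [GZ]). Let $S\subset S^3$ be a smooth sphere with exactly two complex tangencies, both elliptic. Let $\mathbb D$ be the closed unit disc. There is a smooth embedding $(-1,1)\times\mathbb D\to D$ that is holomorphic on each disc and maps $(-1,1)\times\partial\mathbb D$ onto $S$ minus these two points. At the two ends, the discs shrink to these points. By the maximum principle, the discs are properly embedded and transverse to $S^3$, and their boundaries are positively transverse to $\xi_0$.

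**(D) Quasipositive links.** Every quasipositive link is isotopic to the transverse intersection of $S^3$ with a smooth algebraic curve [R1]. Conversely, let Σ be a properly embedded symplectic surface in a round ball in $\mathbb C^2$, transverse to the boundary. If $\partial\Sigma$ is positively transverse to the standard contact structure, then it is quasipositive [BO]. A quasipositive knot satisfies $\overline{sl}=2g_4-1$ and bounds a ribbon surface of genus $g_4$ [R2].

**(E) Recognition of $\mathbb C^2$** ([Gr]; [MS, Theorem 9.4.2]). Suppose that a connected exact symplectic 4-manifold is identified, outside a compact set, with the complement of a compact star-shaped domain in $\mathbb C^2$. Then it is symplectomorphic to $\mathbb C^2$ by a map that agrees with this identification outside a larger compact set.

**(F) Minimal presentations.** A braid with the minimal number of strands maximizes the self-linking number in its link type [DP, LM]. A minimal rectangular diagram maximizes the Thurston–Bennequin number [DP].

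A closed $n$-braid with exponent sum $e$ has $sl=e-n$, and its mirror has $sl=-e-n$. The Thurston–Bennequin numbers of a rectangular diagram and its mirror add up to minus its size. So, writing $mL$ for the mirror image, (F) gives
$$\operatorname{braid}(L)=-\tfrac12\big(\overline{sl}(L)+\overline{sl}(mL)\big),\qquad
\operatorname{arc}(L)=-\overline{tb}(L)-\overline{tb}(mL).\tag{3}$$

## 3. A symmetric position for the sphere

Transverse links are always positively transverse. Consider the two free $G$-orbits
$$P_{\rm Leg}=\{t=0,\ w^4=-1\},\qquad P_{\rm tr}=\{t=\pm\tfrac1{\sqrt2},\ w=\pm\tfrac1{\sqrt2}\}.$$

**Lemma 4.** *Let $L\subset(S^3,\xi_0)$ be Legendrian or transverse. Let $S$ be a cooriented sphere meeting $L$ transversally in four points. After an isotopy of $S$ through spheres transverse to $L$, there is a coorientation-preserving contactomorphism φ of $S^3$ with $\varphi(S_0)=S$, as cooriented spheres, such that $\varphi^{-1}(L)$ is in standard position. The orbit is $P_{\rm Leg}$ in the Legendrian case and $P_{\rm tr}$ in the transverse case.*

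*Proof.* Let α define $\xi_0$, and put $\beta=\alpha|_S$. The contact vector field $v_H$ with $\alpha(v_H)=H$ satisfies
$$\iota_{v_H}(\alpha\wedge d\alpha)=H\,d\alpha+\alpha\wedge dH .$$
So $v_H$ is positively transverse to $S$ exactly when $H|_S$ is dividing.

*Step 1. We find such a field that is tangent to $L$ near $S$.*

Suppose first that $L$ is Legendrian. Perturb $S$ so that its foliation is Morse–Smale and the four points of $L\cap S$ lie on distinct leaves that are not separatrices. Each of these leaves runs from a source to a sink. A dividing function $u$ is positive at sources and negative at sinks, so it has a zero on each of these leaves.

Flowing along the leaves gives a diffeomorphism $h$ of $S$ that carries the four points to these zeros and satisfies $h^*\beta=g\beta$ with $g>0$. The function $(u\circ h)/g$ is dividing for β and vanishes on $L\cap S$. Rename it $u$, and extend it to a function $H$ that vanishes on $L$. Along $L$ we have $v_H\in\xi_0$ and $d\alpha(v_H,\dot L)=0$. Thus $v_H$ is tangent to $L$.

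Suppose now that $L$ is transverse. Choose α and coordinates near each $p\in L\cap S$ so that $\alpha=d\zeta+\varrho^2d\theta$ and $L=\{\varrho=0\}$. Isotope $S$ to equal $\{\zeta=0\}$ there, and apply (A) to get a dividing function $u$.

Near $p$, the dividing condition says that $2u-\varrho\,\partial_\varrho u$ has the sign of $u(p)\neq0$. Replace $u$ by
$$u(p)+\kappa(\varrho/\eta)\,(u-u(p)),$$
where $\kappa=0$ near $0$ and $\kappa=1$ on $[1,\infty)$. On $\{\varrho\le\eta\}$ the expression $2u-\varrho\,\partial_\varrho u$ is now $2u(p)+O(\eta)$. So $u$ remains dividing for small η. Extend it to a function $H$ that is constant near each $p$. There $v_H$ is a multiple of $\partial_\zeta$, so it is tangent to $L$.

*Step 2. We obtain a neighbourhood of infinite length.*

The flow of $v_H$ gives a neighbourhood $[-\eta,\eta]\times S$, with first coordinate $x$, in which $L$ is vertical. The form $H\,\alpha\wedge dx$ vanishes along $L$. In the Legendrian case this is because $H=0$ there. In the transverse case it is because the levels of $x$ are tangent to $\xi_0$ along $L$.

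Choose a smooth $\chi(x)$ that is positive on $(-\eta,\eta)$, zero elsewhere, and equal to $1$ at $0$. Then
$$\iota_{v_{\chi H}}(\alpha\wedge d\alpha)=\chi\,\iota_{v_H}(\alpha\wedge d\alpha)+\chi'H\,\alpha\wedge dx .$$
Hence $v_{\chi H}$ is tangent to $L$, and $dx(v_{\chi H})=\chi$. Its flow gives a contact embedding of $(\mathbb R\times S,\ker(\beta+u\,dx))$ in which $L$ is $\mathbb R\times(L\cap S)$.

*Step 3. We identify this neighbourhood with the model.*

By (A), $u^{-1}(0)$ is one circle, and $du\ne0$ along it. Identify $S$ with $S_0$, preserving orientation, so that $\{u>0\}$ becomes $\{t<0\}$. In the Legendrian case, arrange also that $L\cap S$ becomes $P_{\rm Leg}$. After multiplication by the positive function $-t/u$, the contact form is $\beta'-t\,dx$.

By (1), the linear path from this form to $\alpha_0$ consists of contact forms. Its Gray vector field is invariant under translation in $x$. It therefore integrates to a translation-equivariant isotopy, which takes vertical lines to vertical lines.

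The isotopy preserves the cylinder $\{t=0\}$, because this is the locus where $\partial_x$ lies in the contact plane. On that cylinder the Gray field is tangent both to the cylinder and to the contact planes, so it is vertical. In the Legendrian case, $L$ thus remains $\mathbb R\times P_{\rm Leg}$.

In the transverse case, $L$ becomes the vertical lines over two points in each open hemisphere. Where $t\neq0$, the field $\partial_x$ is transverse to $\xi_0$. So at such a point an $x$-independent Hamiltonian can have any prescribed value and any prescribed differential on $\xi_0$. Its contact vector field can therefore take any prescribed value. Cutting off such Hamiltonians on $S_0$, we move the four lines to $\mathbb R\times P_{\rm tr}$ by a translation-equivariant contact isotopy.

We now have a contact embedding of $(\mathbb R\times S_0,\ker\alpha_0)$ in which $L$ has the required form. The image of $\{0\}\times S_0$ is a section of $\mathbb R\times S\to S$. It is isotopic to $S$ through sections, all of which are transverse to $L$. By (B), the restriction of the embedding to $[-1,1]\times S_0$ extends over the two complementary balls. ∎

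## 4. Proof of Theorem 2

Take a Legendrian or transverse representative $L$ of the given link type, and put it in the standard position of Lemma 4. Fix $\rho\in G$.

If $L$ is Legendrian, all four links $L_{ij}$ are Legendrian. If $L$ is transverse, the positive points of $P_{\rm tr}$ are those with $t<0$. So ρ reverses the signs exactly when $\rho^*\lambda_0=-\lambda_0$, and all four links are positively transverse.

Let $q$ denote $tb$ or $sl$, according to the case. Then $q(L_{ij})$ is the linking number of $L_{ij}$ with a small push-off along a fixed vector field on $S^3$. For $tb$ this is the Reeb field, and for $sl$ it is a nowhere zero section of $\xi_0$. Denote push-offs by primes. Bilinearity of the Gauss integral gives
$$\sum_{i,j}(-1)^{i+j}q(L_{ij})
=\operatorname{lk}(Y_0-Y_1,\,X_0'-X_1')+\operatorname{lk}(X_0-X_1,\,Y_0'-Y_1').$$
The cycles $X_0-X_1$ and $X_0'-X_1'$ lie in the interior of $H_+$. The other two lie in the interior of $H_-$. Both linking numbers vanish, so
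$$q(L_{00})+q(L_{11})=q(L_{01})+q(L_{10}).\tag{4}$$

By (2), and since ρ preserves $\xi_0$, we have $q(L_{11})=q(L_{00})$ and $q(L_{10})=q(L_{01})$. Hence $q(L_{01})=q(L)$.

Thus every value of $tb$ or $sl$ attained in a link type is attained in each of its mutants. Mutation is a symmetric relation, so $\overline{tb}$ and $\overline{sl}$ are preserved. Mirror images of mutants are mutants, so (3) completes the proof. ∎

## 5. Proof of Theorem 1

### 5.1. Two lemmas

Consider two disjoint arcs properly embedded in Δ, transverse to $S_0$ and avoiding the poles. Suppose that $dt\neq0$ along both. Each arc then has a *lower* and an *upper* endpoint with respect to $t$. Call this tangle *admissible* if some graph $t=c(\psi)$ in $S_0$ has both lower endpoints strictly below it and both upper endpoints strictly above it. Admissibility is an open condition and is preserved by $G$.

**Lemma 5.** *Every admissible tangle is isotopic, through admissible tangles, to a $G$-invariant tangle $\Theta_*=\Delta\cap\{w=\pm a\}$ with $0<a<1$. The endpoints may move during the isotopy.*

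*Proof.* Write $w=\sqrt{1-t^2}\,g$, so that Δ minus the poles is $(-1,1)\times\mathbb D$. After a perturbation, the endpoints lie on four distinct meridians.

Choose $t_1$ close to $1$. Slide the lower endpoints down their meridians to the level $-t_1$, and the upper endpoints up to $t_1$. To do this, parametrize a very short terminal piece of each arc by $1-|g|$ and stretch its $t$-coordinate monotonically. The four pieces stay near four different meridians, so the arcs remain disjoint. The original function $c$ shows that the tangle remains admissible.

The arcs are now graphs of maps $g_1,g_2:[-t_1,t_1]\to\mathbb D$. The remaining isotopies preserve $t$, so they are admissible with $c=0$.

First move the endpoints so that they are antipodal on each of the two end circles. Next choose a smooth argument $\theta(t)$ of $g_1(t)-g_2(t)$, and gradually rotate each level $t$ through the angle $-\theta(t)$. Now $g_1-g_2$ is real and positive, and $(g_1,g_2)=(1,-1)$ at both ends. Finally, interpolate linearly to the pair $\pm\sqrt{1-t_1^2}/\sqrt{1-t^2}$. This gives $\Theta_*$ with $a=\sqrt{1-t_1^2}$. ∎

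The next lemma is the standard passage from a weak filling of $S^3$ to a strong one, due to Eliashberg, with a surface carried along.

**Lemma 6.** *Let $(W,\Omega=d\lambda)$ be a compact connected exact symplectic 4-manifold with $\partial W\cong S^3$. Let α be a positive contact form on $\partial W$ with $\alpha\wedge\Omega>0$. Let Σ be a properly embedded symplectic surface, transverse to $\partial W$, with $\alpha>0$ on $\partial\Sigma$. Then $\partial\Sigma$ is quasipositive.*

*Proof.* By (B), $\ker\alpha$ is the standard contact structure. Choose a collar $(-1,0]_y\times\partial W$ in which Σ is a product, and pull α back to it. Choose $\eta>0$ so small that
$$dy\wedge\alpha\wedge\Omega>\eta^2\,|d\alpha\wedge\Omega|\qquad\text{for }y\ge-\eta .$$
Let $g=\exp(-1/(y+\eta))$ for $y>-\eta$, and $g=0$ elsewhere. Thus $g=(y+\eta)^2g'$. Let χ equal $1$ outside $\{y>-\eta/2\}$ and vanish near $\partial W$. For a large constant $M$, put
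$$\lambda'=\chi\lambda+Mg\alpha .$$

For $-\eta\le y\le-\eta/2$,
$$(d\lambda')^2=\Omega^2+2Mg'\big(dy\wedge\alpha\wedge\Omega+(y+\eta)^2d\alpha\wedge\Omega\big)+2M^2gg'\,dy\wedge\alpha\wedge d\alpha>0 .$$
For $y\ge-\eta/2$, the $M^2$ term dominates. On Σ we have $d\lambda'=d(\chi\lambda)+Mg'\,dy\wedge\alpha$, which is also positive for large $M$.

Near $\partial W$, the form $d\lambda'$ is that of the symplectization, and Σ is a cylinder. Attach the rest of the symplectization and of the cylinder. By (E), the result is $\mathbb C^2$, and at infinity the surface is the cone over the transverse link $\partial\Sigma$. Apply (D) in a large round ball. ∎

### 5.2. Cutting along a Levi-flat ball

Let $L$ be quasipositive, with a given mutation sphere. By (D) we may take $L=A\cap S^3$, where $A$ is a smooth algebraic curve transverse to $S^3$. Then $L$ is a transverse link. Let φ be given by Lemma 4.

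By the contact disc theorem [Ge, Theorem 2.6.7], we may change φ so that near each pole it agrees with a unitary map. This takes a contact isotopy supported in two small balls disjoint from $L$.

The sphere $S=\varphi(S_0)$ now has exactly two complex tangencies, and both are elliptic. Let $B$ be the union of these two points and the discs given by (C).

In the unitary coordinates at either tangency, a sufficiently small disc has its boundary in $\{\operatorname{Re}z=0\}$. By the maximum principle, $z$ is constant on it. So $B$ is a unitary image of Δ near each of these points. Thus $B$ is a smooth 3-ball transverse to $S^3$. It separates $D$ into pieces $D_\pm\supset\varphi(H_\pm)$.

*Coordinates near $B$.* Pull back the boundaries of the discs by φ. They foliate $S_0$ minus the poles by circles transverse to the meridians, and near the poles they are levels of $t$. An isotopy along the meridians, supported away from the poles, carries the levels of $t$ to these circles. This isotopy is induced by a contact isotopy of $S^3$ whose Hamiltonian vanishes on $S_0$. After composing φ with it, we may assume that φ maps the levels of $t$ in $S_0$ to the boundaries of the discs.

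Before this change, the equator separated the positive points of $\varphi^{-1}(L)\cap S_0$, below it, from the negative points. After the change, a graph $t=c(\psi)$ does so.

Extend $\varphi|_{S_0}$ to a diffeomorphism $\Delta\to B$ that is unitary near the poles and takes the levels of $t$ to the holomorphic discs. This is possible because $\mathrm{Diff}^+(\mathbb D)\to\mathrm{Diff}^+(\partial\mathbb D)$ is a fibration with connected fibre. The extension preserves the orientations of the discs, since both families have positively transverse boundaries.

Choose a vector field near $B$ that is transverse to $B$ and equals $\varphi_*\partial_x$ on $S^3$. For small δ its flow gives an orientation-preserving embedding
$$\Phi:N=(-\delta,\delta)\times\Delta\longrightarrow D$$
that equals φ on $\partial N=(-\delta,\delta)\times S_0$. Here $N$ is oriented by $dx\wedge dt\wedge r\,dr\wedge d\psi$. Along $\{x=0\}$, including at the poles, Φ takes the $w$-planes to complex lines. After decreasing δ, we therefore have
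$$\Phi^*d\lambda_0\wedge dx\wedge dt>0\ \text{ on }N,\qquad
\Phi^*\lambda_0|_{\partial N}\text{ is a positive multiple of }\alpha_0.\tag{5}$$

*The intersection with the curve.* By Sard's theorem, a small generic translate of $A$ is transverse to $B$. Replace $A$ by such a translate. This changes $L$ by a small isotopy transverse to $S$.

At a point of $A\cap B$, the tangent spaces of $A$ and of the holomorphic disc are distinct complex lines. They therefore meet transversally and positively. After decreasing δ again,
$$dx\wedge dt>0\quad\text{on }\Phi^{-1}(A).\tag{6}$$

Let $\Theta^-_x\subset\Delta$ be the slice of $\Phi^{-1}(A)$ at $x$. By (6), $t$ has no critical point on $\Theta_0^-$. So $\Theta^-_0$ has no closed components and consists of two arcs. They are transverse to $S_0$ because $L$ is transverse to $S$.

Also by (6), the oriented boundary of $A$ runs in the direction of increasing $x$ at lower endpoints, and of decreasing $x$ at upper endpoints. The lower endpoints are thus the positive points, so $\Theta_0^-$ is admissible. Decrease δ so that every $\Theta_x^-$ is admissible.

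### 5.3. Regluing

Fix $\rho\in G$ and let $\varepsilon=\varepsilon(\rho)$. Take disjoint copies $W_\pm$ of $D_\pm\cup\Phi(N)$. Glue them by identifying $\Phi(x,p)\in W_-$ with $\Phi(x,\rho p)\in W_+$. The result is a compact connected oriented manifold $W$ with $\partial W\cong S^3$. We identify the overlap with $N$, using the coordinates of $W_-$.

On $W_-$ take the form $\lambda_-=\lambda_0$ and the surface $\Sigma_-=A\cap W_-$. On $W_+$ take $\lambda_+=\varepsilon\lambda_0$ and $\Sigma_+=A\cap W_+$, with its orientation multiplied by ε. Then $d\lambda_\pm$ is positive on $\Sigma_\pm$, and $\lambda_\pm$ is positive on $\Sigma_\pm\cap\partial W$.

Since $\rho^*t=\varepsilon t$ and $\rho^*\alpha_0=\varepsilon\alpha_0$, properties (5) and (6) hold on $N$ for both pairs $(\lambda_\pm,\Sigma_\pm)$. The slices of $\Sigma_+$ are $\Theta^+_x=\rho\,\Theta_x^-$.

**The surface.** Let γ be a path from $\Theta^-_0$ to $\Theta_*$ given by Lemma 5, and put $J=[-\delta/2,\delta/2]$. Define a smooth family of admissible tangles $\Theta_x$ as follows. To the left of $J$ it is $\Theta_x^-$, and to the right of $J$ it is $\Theta_x^+$. Over $J$ it runs through
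$$\Theta^-_{-\delta/2}\ \longrightarrow\ \Theta^-_0\ \xrightarrow{\ \gamma\ }\ \Theta_*=\rho\,\Theta_*\ \xrightarrow{\ \rho\gamma^{-1}}\ \Theta^+_0\ \longrightarrow\ \Theta^+_{\delta/2}.$$
The outer arrows follow the given families, and $\Theta_x=\Theta_*$ near $x=0$. The trace of this family joins $\Sigma_-$ to $\Sigma_+$. We obtain a properly embedded oriented surface $\Sigma\subset W$, transverse to $\partial W$, with $dx\wedge dt>0$ on $\Sigma\cap N$.

For $\rho=1$, the link $\partial\Sigma$ is obtained from $L$ by inserting a spherical braid on one side of $S$ and its inverse on the other. So it is isotopic to $L$ through links transverse to $S$, and it is in standard position with orbit $\partial\Theta_*$. For general ρ, the link $\partial\Sigma$ is the corresponding mutant $L_{01}$ of this link. By §2.3, every mutant along the given sphere arises in this way.

It remains to construct forms satisfying the hypotheses of Lemma 6.

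**The forms.** Let $\kappa:(-\delta,\delta)\to[0,1]$ be a smooth function equal to $0$ to the left of $J$ and to $1$ to the right of $J$. Put
$$\lambda=(1-\kappa(x))\lambda_-+\kappa(x)\lambda_+$$
on $N$, and extend λ by $\lambda_\pm$ to all of $W$. Let $\Omega=d\lambda$. It may be degenerate over $J$, but (5) gives
$$\Omega\wedge dx\wedge dt=\big((1-\kappa)\,d\lambda_-+\kappa\,d\lambda_+\big)\wedge dx\wedge dt>0\quad\text{on }N.\tag{7}$$

Choose a smooth function $f(x)\ge0$ with compact support in $(-\delta,\delta)$ and with $f=1$ on $J$. By (5), the contact structures defined by $\lambda_\pm$ agree on $\partial N$, with their coorientations. Let α be a contact form for the glued structure that equals $\alpha_0$ over the support of $f$.

For each $x$, statement (∗) gives a dividing function $u_x$ for $\beta_0$ with these properties:

- it is positive at the lower endpoints of $\Theta_x$;
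- it is negative at the upper endpoints of $\Theta_x$;
- it equals $-t$ near the poles.

These conditions are convex in $u_x$, and a function that works for $x$ also works for nearby values. A partition of unity therefore makes $u=u_x$ smooth in $x$. By the choice of signs,
$$u\,dx>0\quad\text{on }\partial\Sigma\cap\partial N.\tag{8}$$

On $\partial N$, the form
$$\beta_0\wedge dx\wedge dt=\tfrac12(1-t^2)\,dx\wedge dt\wedge d\psi$$
is nonnegative and vanishes only at the poles. At the poles, $t\,\partial_t$ points out of $N$. Contracting (7) with it gives $u\,dx\wedge\Omega=-t\,dx\wedge\Omega>0$ there. By compactness there is a constant $C>0$ such that, over the support of $f$,
$$C\,\beta_0\wedge dx\wedge dt+u\,dx\wedge\Omega>0\quad\text{on }\partial N.\tag{9}$$

For $k>0$ define
$$\alpha_k=\alpha+kfu\,dx,\qquad
\Omega_k=\Omega+Ckf\,dx\wedge dt=d(\lambda-Ckft\,dx).$$
The form $\alpha_k$ is a positive contact form by (1), because $-t+kfu$ is dividing for each $x$. Moreover,
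$$\begin{aligned}
\Omega_k^2&=\Omega^2+kf\cdot 2C\,\Omega\wedge dx\wedge dt &&\text{on }W,\\
\Omega_k&=\Omega+kf\cdot C\,dx\wedge dt&&\text{on }\Sigma,\\
\alpha_k&=\alpha+kf\cdot u\,dx&&\text{on }\partial\Sigma,\\
\alpha_k\wedge\Omega_k&=\alpha\wedge\Omega+kf\cdot\big(C\,\beta_0\wedge dx\wedge dt+u\,dx\wedge\Omega\big)&&\text{on }\partial W.
\end{aligned}$$

In each line, the first term is positive outside the compact set $J\times\Delta$, because there the data are those of $W_\pm$. The factor multiplying $kf$ is positive over the support of $f$. This follows from (7), the construction of Σ, (8) and (9), respectively. Since $f=1$ on $J$, all four expressions are positive for large $k$.

Lemma 6 now applies to $(W,\Omega_k,\alpha_k,\Sigma)$. Hence the mutant $\partial\Sigma$ is quasipositive.

Finally, let $K$ be a quasipositive knot and $K'$ a mutant. Both are quasipositive, so (D) and Theorem 2 give
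$$2g_4(K')-1=\overline{sl}(K')=\overline{sl}(K)=2g_4(K)-1 .$$
If this genus is zero, then $K'$ is ribbon by (D). ∎

## 6. Proof of Theorem 3

Let $K$ be a knot in standard position, and form the four knots $K_{ij}$ of §2.3. Write $-K$ for the concordance inverse.

**Proposition 7.** $g_4\big(K_{00}\,\#\,{-K_{01}}\,\#\,K_{11}\,\#\,{-K_{10}}\big)\le1$.

*Proof.* Put $E=H_+$. Reflect $Y_0$ and $Y_1$ in $S_0$ and reverse their orientations, obtaining tangles $\bar Y_0,\bar Y_1\subset E$. The four tangles
$$(T_1,T_2,T_3,T_4)=(X_0,\bar Y_0,X_1,\bar Y_1)$$
have the same oriented boundary $P$. Each consists of two arcs. With indices taken modulo 4, the pairs $(E,T_j)\cup-(E,T_{j+1})$ are, in order,
$$K_{00},\quad -K_{01},\quad K_{11},\quad -K_{10}.$$

Regard $S^4$ as $\partial(E\times\mathbb D)$, with corners rounded. Choose disjoint closed arcs $I_1,\dots,I_4\subset\partial\mathbb D$ in cyclic order. Set
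$$Z=(\partial E\times\mathbb D)\cup\bigcup_j(E\times I_j),\qquad
F=(P\times\mathbb D)\cup\bigcup_j(T_j\times I_j).$$
Then $Z$ is $S^4$ with the interiors of four disjoint balls removed. The surface $F\subset Z$ is properly embedded and orientable. Its boundary consists of the four knots above, possibly all replaced by their inverses.

The surface $F$ consists of four discs and eight bands, so its Euler characteristic is $-4$. It is connected, because each boundary knot meets all four discs. It has four boundary components, so its genus is one.

Join the four boundary components in a chain by three disjoint arcs in $F$. Remove tubular neighbourhoods of these arcs from $(Z,F)$. What remains of $Z$ is the complement of a smooth ball in $S^4$, hence a 4-ball. What remains of $F$ has genus one, and its boundary is the stated connected sum or its inverse. ∎

Let $y$ be as in Theorem 3, and put $K'=K_{01}$. By (2), $y(K_{11})=y(K)$ and $y(K_{10})=y(K')$. Proposition 7 gives
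$$|2y(K)-2y(K')|\le1 .$$
If $y$ is integer-valued, this forces $y(K)=y(K')$.

The invariant τ is an integer-valued concordance homomorphism, is unchanged by reversal, and satisfies $|\tau|\le g_4$ [OS1]. For $0<\theta\le1$, the invariant $\Upsilon(\theta)/\theta$ is a concordance homomorphism that is unchanged by reversal and bounded by $g_4$ [OSS]. Furthermore,
$$\Upsilon_K(\theta)=-2\big((1-\tfrac\theta2)\,i+\tfrac\theta2\,j\big)$$
for some integers $i,j$ [Li]. So $\Upsilon(\theta)/\theta$ is integer-valued when $\theta=2/n$. This proves Theorem 3. ∎
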